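\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Heisenberg ferromagnet]{Low temperature expansion to all orders
for quantum Heisenberg ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{primary 82B10; secondary 82B20, 60K35}

\keywords{Heisenberg ferromagnet, spin waves, exclusion process,
Boltzmann-Gibbs principle, asymptotic expansion}

\begin{abstract}
We prove that the pressure of the quantum Heisenberg ferromagnet on
$\bb Z^d$, $d\ge 2$, has a complete asymptotic expansion at low
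temperature, for every spin and every finite range coupling. The
expansion is uniform in the magnetic field, zero field included, and
its coefficients are determined by systems of finitely many magnons.
The proof rests on heat kernel estimates for labeled exclusion
processes and on a Boltzmann-Gibbs principle for the spin current.
\end{abstract}

\maketitle

\section{Introduction}

Spin wave theory describes a quantum ferromagnet at low temperature as
a dilute gas of magnons and produces a formal series for its free
energy. It is an old question whether this series is asymptotic to the
true free energy. The first term goes back to Bloch \cite{bl}. In
dimension $3$, Dyson \cite{dy} computed the series up to the order
$T^5$, where the interaction first appears, and Hofmann \cite{ho} went
further. The difficulty lies at zero field, where the magnons have no
gap and perturbation theory is infrared singular.

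Conlon and Solovej \cite{cs} and T\'oth \cite{t} obtained one-sided
bounds of the correct order. The leading term of the free energy was
established by Correggi, Giuliani and Seiringer \cite{cgs} in
dimension $3$, by Napi\'orkowski and Seiringer \cite{ns} in dimension
$1$ and by Klippel \cite{k1}, \cite{k2} in dimension $2$. Benedikter
\cite{be} derived the first interaction correction, as an upper bound,
in the limit of large spin. Spontaneous magnetization for $d\ge3$ is
proved in the recent preprint \cite{o}. (We recall that companion
preprints treat Bloch's law and its first lattice correction, but we
have not consulted them.) Complete expansions are known for classical
spins: see Bricmont, Fontaine, Lebowitz, Lieb and Spencer \cite{bf}
for rotators, and Balaban and O'Carroll \cite{bo} and Giuliani and Ott
\cite{go} for $O(N)$ models in $d\ge 3$. The arguments of \cite{bf},
\cite{go} start from reflection positivity, which the quantum
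ferromagnet does not have.

We obtain in this article the expansion to all orders for the quantum
model, at fixed spin and in every dimension $d\ge 2$. The method comes
from Landim \cite{l}. There, the space-time correlations of the
symmetric exclusion process are expressed by Duhamel's formula through
the semigroup of $n$ particles, the collisions are controlled by a
Gaussian estimate, and a Boltzmann-Gibbs principle results. The
imaginary time correlations of the ferromagnet obey equations driven
by the same semigroup. Two new obstacles appear. The equations raise
the degree, and we close them by a Lee-Yang argument. Time is
periodic, so that a magnon winds many times in a weak field, and we
control the windings by an induction on scales.

Fix $d\ge2$, a spin $S\in\{1/2,1,\dots\}$ and a transition probability
$w(\cdot)$ on $\bb Z^d$ which is symmetric, irreducible and of finite
range, with $w(0)=0$. On the torus $(\bb Z/N\bb Z)^d$, let
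$$
H\;=\;\frac 1S\sum_{\{x,y\}} w(y-x)\,\big(S^2-\mb S_x\cdot\mb S_y\big)\;,
\qquad n_x\;=\;S-S^3_x\;,\qquad \mc N\;=\;\sum_x n_x\;.
$$
The operator $n_x$ counts the magnons at $x$. A magnetic field $h\ge0$
enters through the fugacity $z=e^{-\beta h}$, so that zero field is
$z=1$. The pressure is
$$
p(\beta,z)\;=\;\lim_{N\to\infty}N^{-d}\log Z_N\;,\qquad
Z_N\;=\;\Tr z^{\mc N}e^{-\beta H}\;.
$$
By the Lee-Yang theorem for this model (\cite{as}, \cite{sf}; see
\cite[Theorem 5]{fr}), all zeros of $Z_N$ lie on the circle $|z|=1$.
The limit therefore exists locally uniformly in the unit disc, where
$|p(\beta,z)|\le -2S\log(1-|z|)$ and
$$
p(\beta,z)\;=\;\sum_{n\ge1}b_n(\beta)\,z^n\;.
$$
The coefficient $b_n$ involves only the states with at most $n$
magnons. Denote by $\rho=z\,\partial_z p$ the density of magnons. The
magnetization is $S-\rho$.

\begin{theorem}
\label{t1}
There exist integers $m_j\ge0$ and continuous functions
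$c_{j,m}:[0,1]\to\bb R$, $j\ge d$, $0\le m\le m_j$, with the following
property. For every $J\ge d$ there is a finite constant $C$ such that
$$
\sup_{0\le z\le 1}\Big|\,p(\beta,z)-\sum_{j=d}^{J}\sum_{m=0}^{m_j}
c_{j,m}(z)\,\frac{(\log\beta)^m}{\beta^{j/2}}\Big|
\;\le\;\frac{C}{\beta^{J/2+1/4}}
$$
for all $\beta\ge2$. If $d$ is even, only even $j$ occur. Moreover,
each $b_n(\beta)$ has an asymptotic expansion
$\sum_{j,m}b_{n,j,m}\,\beta^{-j/2}(\log\beta)^m$, and
$c_{j,m}(z)=\sum_{n\ge1}b_{n,j,m}z^n$ for $0\le z<1$.
\end{theorem}

In particular, the coefficients at zero field are the Abel sums
$$
c_{j,m}(1)\;=\;\lim_{z\uparrow1}\sum_{n\ge1}b_{n,j,m}\,z^n\;.
$$
Thus one may expand at fixed fugacity and then remove the field term
by term. Every term has a finite limit, and the resulting series is
asymptotic to the true pressure. This holds also in dimension $2$,
where there is no ordered state around which to expand. The next
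result concerns the magnetization.

\begin{theorem}
\label{t2}
For every $J\ge d$ and $\gamma>0$ there is a finite constant $C$ such
that $|c'_{j,m}(z)|\le C(1-z)^{-\gamma}$ for $j\le J$ and
$$
\Big|\,\rho(\beta,z)-\sum_{j=d}^{J}\sum_{m=0}^{m_j}
z\,c'_{j,m}(z)\,\frac{(\log\beta)^m}{\beta^{j/2}}\Big|
\;\le\;\frac{C}{(1-z)^{\gamma}\,\beta^{J/2+1/4}}
$$
for all $\beta\ge2$, $0\le z<1$.
\end{theorem}

The magnetization is therefore expanded to all orders in any field
larger than a power of the temperature. We do not obtain the expansion
of the spontaneous magnetization, for which $z\uparrow 1$ is taken
first, and we do not evaluate individual coefficients in closed form.
The energy can be treated at zero field.

\begin{corollary}
\label{t3}
The left and right derivatives of $p(\cdot,1)$ have a complete
asymptotic expansion, obtained by differentiating that of $p(\cdot,1)$
term by term.
\end{corollary}

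\section{Labeled exclusion processes}
\label{sec2}

This section compares $n$ exclusion particles with independent ones.
Let $P_t(x)$ be the transition probability of the random walk with
jump rates $w$. Its Fourier transform is $e^{-t\varepsilon(k)}$, where
$\varepsilon(k)=\sum_x w(x)(1-\cos k\cdot x)$. We use the standard
bounds
\begin{equation}
\label{hk}
|\nabla^jP_t(x)|\;\le\;C\,(1+t)^{-(d+j)/2}\,e^{-c|x|/\sqrt{1+t}}\;,
\qquad j=0,1\;.
\end{equation}

Let $q=2S$ and call \emph{slots} the points of
$\bb Z^d\times\{1,\dots,q\}$. Place $n$ labeled particles in distinct
slots, and exchange the contents of a slot above $x$ and a slot above
$y$ at rate $w(y-x)/q$. The positions $\mb x=(x_1,\dots,x_n)$ form a
Markov chain on the set $\mc B_n$ of vectors in which no site occurs
more than $q$ times. Its generator is
\begin{align*}
(L_nF)(\mb x)\;&=\;\sum_{i,y}w(y-x_i)
\Big(1-\frac{\#\{j:x_j=y\}}q\Big)[F(\mb x^{i,y})-F(\mb x)]\\
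&\quad+\;\frac1q\sum_{i<j}w(x_j-x_i)[F(\mb x^{i\leftrightarrow j})-F(\mb x)]\;.
\end{align*}
Here $\mb x^{i,y}$ is obtained by replacing $x_i$ with $y$, and
$\mb x^{i\leftrightarrow j}$ by exchanging two coordinates. Denote by
$p_t(\mb x,\mb y)$ the transition probability. Let $q^n\pi(\mb x)$ be
the number of ways to choose distinct slots above $x_1,\dots,x_n$. The
measure $\pi$ is reversible, $q^{-n}\le\pi\le1$, and $\pi(\mb x)=1$
when the $x_i$ are distinct. Each particle is a random walk with
kernel $P_t$, and each pair evolves with generator $L_2$.

\begin{lemma}
\label{s1}
Fix $n\ge1$ and $\mb x$ in $\mc B_n$. Let
$F_t=e^{tL_n}\mb 1_{\{\mb x\}}$, extended by zero outside $\mc B_n$.
There is a finite constant $C=C(n,d,w,S)$ such that
$F_t\le Cp_t(\mb x,\cdot)$ and
\begin{gather}
\label{e1}
\sum_{\mb y}\Big|F_t(\mb y)-\pi(\mb x)\prod_{i}P_t(y_i-x_i)\Big|
\;\le\;\frac{C\log(2+t)}{1+t}\;,\\
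\label{e2}
\sum_{\mb y,i,y}w(y-y_i)\,\big|F_t(\mb y^{i,y})-F_t(\mb y)\big|
\;\le\;\frac C{\sqrt{1+t}}\;\cdot
\end{gather}
\end{lemma}

For $q=1$, comparisons of this kind are due to Ferrari, Presutti,
Scacciatelli and Vares \cite{fpsv} and to Andjel \cite{an}.

\begin{proof}
Say that there is a collision when two particles are within the range
of $w$. We claim that a collision at time $t$ has probability at most
$C(1+t)^{-d/2}$. It is enough to take $n=2$. For $q=1$,
\cite[Theorem 3.1]{l} gives
$$
p_t(\mb x,\mb y)\;\le\;C(1+t)^{-d}\exp\{-|\mb x-\mb y|^2/Ct\}
$$
for $t>C$ and $|\mb x-\mb y|\le t/\log t$. Sum this over the
collisions, and use \eqref{hk} for the remaining $\mb y$. For $q\ge2$,
the difference of the two positions is a reversible walk on $\bb Z^d$
whose invariant measure lies between $1/2$ and $1$ and whose
conductances dominate $w$. It satisfies the Nash inequality of
$\bb Z^d$, so its kernel is at most $C(1+t)^{-d/2}$ by \cite{cks}.

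Let $L^0_n$ be the generator of independent walks, let $|\varphi|\le1$
on $(\bb Z^d)^n$ and set $\varphi_u=e^{uL^0_n}\varphi$. On $\mc B_n$,
$(L_n-L^0_n)\varphi_u$ is equal to
$$
\frac1q\sum_{i<j}w(x_j-x_i)\big[\varphi_u(\mb x^{i\leftrightarrow j})
-\varphi_u(\mb x^{i,x_j})-\varphi_u(\mb x^{j,x_i})+\varphi_u(\mb x)\big]\;.
$$
This mixed second difference vanishes outside the collisions and is at
most $C/(1+u)$ by \eqref{hk}. By Duhamel's formula, the $\ell^1$
distance between the two laws at time $t$ is at most
$$
C\int_0^t\frac{ds}{(1+s)^{d/2}(1+t-s)}\;\le\;\frac{C\log(2+t)}{1+t}\;\cdot
$$
By reversibility, $F_t(\mb y)=\pi(\mb x)p_t(\mb x,\mb y)/\pi(\mb y)$.
Since $\pi(\mb y)=1$ outside the collisions, \eqref{e1} follows.
Estimate \eqref{e2} is a consequence of \eqref{e1} and \eqref{hk}.
\end{proof}

\section{Space-time correlations}
\label{sec3}

We show in this section that a local operator can be replaced, inside
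a correlation, by a polynomial in averaged fields.

Fix a large number $B$, and let $B\le\beta\le e^2B$, $0<z<1$. Set
$\eta=1/20$ and
$$
\tau=B^{1-\eta/d}\;,\qquad \delta^2=B^{-d/2+3\eta}\;,\qquad
\theta=B^{-2\eta}\;,\qquad R=\lceil B^\eta\rceil\;.
$$
It will matter in Section \ref{sec5} that these parameters depend on
$B$ and not on $\beta$. For $B$ large,
\begin{equation}
\label{par}
\tau^{-d/2}\le\theta\,\delta^2\;,\qquad \tau^{-1}\le\theta\;,\qquad
R\,\sqrt B\,\delta^2\le\theta\le R^{-1}\;.
\end{equation}
We write $X\lesssim Y$ for $|X|\le C(\log B)^CY$, and call a quantity
\emph{negligible} if it is $O(B^{-K})$ for every $K$. Constants may
depend on $d$, $w$, $S$, on the degrees of the monomials and on the
fixed integers which set the precision. They never depend on $B$,
$\beta$, $z$, positions or times. Some estimates are first proved
under the hypothesis
\begin{equation}
\label{hyp}
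\rho(\beta,z)\;\le\;z\,\delta^2\;,
\end{equation}
which is removed in Corollary \ref{s7}.

\subsection*{The equations}
Identify the spin space at $x$ with the symmetric part of
$(\bb C^2)^{\otimes q}$, one factor for each slot. Let $s_\xi$ remove
the particle from the slot $\xi$, and let $T_{\xi\zeta}$ exchange two
slots. Then $H$ is the sum of $q^{-1}w(y-x)(1-T_{\xi\zeta})$ over the
unordered pairs of slots, $x$, $y$ being their sites. Let
$a_x=q^{-1/2}\sum_\alpha s_{(x,\alpha)}$. We have
$$
[a_x,a^*_y]\;=\;\mb 1\{x=y\}\,(1-2n_x/q)\;,\qquad a^*_xa_x\le n_x\;.
$$
The \emph{normal monomials} $\prod_x(a^*_x)^{i_x}\prod_xa_x^{j_x}$,
$0\le i_x,j_x\le q$, form a basis of the local operators. If an
operator vanishes on the states with at most $n$ particles, all its
monomials contain more than $n$ factors $a$. To see this, take a
monomial with the least number of such factors and apply the operator
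to the state with occupation numbers $j_x$.

For $F$ in $\ell^1(\mc B_n)$, let
$a(F)=\sum_{\mb x}F(\mb x)\,a_{x_1}\cdots a_{x_n}$. We claim that
\begin{equation}
\label{com}
[H,a(F)]\;=\;a(L_nF)-V(F)\;,
\end{equation}
where
$$
V(F)\;=\;\sum_{\mb x,i,y}w(y-x_i)\,[F(\mb x^{i,y})-F(\mb x)]\,X_{\mb x,i,y}
$$
and $X_{\mb x,i,y}$ is a combination, with bounded coefficients, of
normal monomials of degree at least $n+2$ on the sites
$x_1,\dots,x_n,y$. Indeed, $T_{\xi\zeta}$ commutes with
$s_{\xi_1}\cdots s_{\xi_n}$ unless exactly one of $\xi$, $\zeta$
occurs in the product, and
$$
[1-T_{\xi\zeta},s_\xi]\;=\;s_\zeta-s_\xi
\;+\;2\,(s^*_\zeta-s^*_\xi)\,s_\xi s_\zeta\;.
$$
The linear part gives $a(L_nF)$ because the dynamics on the slots is
symmetric. The cubic part is antisymmetric in $\xi$, $\zeta$, so it
only involves differences of $F$. After summation over the slots above
given sites, it yields an operator which lowers the number of
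particles by $n$ and vanishes on the states with at most $n$
particles. This proves the claim. For $n=1$,
\begin{equation}
\label{cur}
V(g)\;=\;\frac2q\sum_b w_b\,(\nabla_bg)\,J_b\;,\qquad
J_b\;=\;n_ya_x-n_xa_y\;.
\end{equation}
Here each bond $b=(x,y)$ is counted once, $w_b=w(y-x)$ and
$\nabla_bg=g(y)-g(x)$. We call $J_b$ the current.

\subsection*{Words}
The \emph{rough letters} are $a_x$, $a^*_x$, and the \emph{smooth
letters} are
$$
\psi_x\;=\;\sum_yP_\tau(y-x)\,a_y
$$
and $\psi^*_x$. In both cases $x$ is the position of the letter. A
\emph{word} of degree $n$ is a list $W=X_1(t_1)\cdots X_n(t_n)$ of
letters with times $\beta\ge t_1\ge\dots\ge t_n\ge0$. Its correlation
is
$$
\av W\;=\;\lim_N Z_N^{-1}\Tr\big[z^{\mc N}e^{-(\beta-t_1)H}X_1
e^{-(t_1-t_2)H}\cdots X_ne^{-t_nH}\big]\;.
$$
For fixed $\beta$, $z$ and $n$, H\"older's inequality for traces
bounds these expressions and their time derivatives uniformly in $N$
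and in the positions. We take the limit along a subsequence for which
they all converge.

Words are read cyclically. Since $a_xz^{\mc N}=z\,z^{\mc N}a_x$, an
annihilation letter at the right end, at time $0$, may be carried to
the left end, at time $\beta$, at the price of a factor $z$. A
creation letter may be carried in the opposite direction at the same
price. By \eqref{com}, inside a correlation and as long as no other
letter is met,
\begin{equation}
\label{duh}
a(F)(t)\;=\;a(e^{rL_n}F)(t-r)\;-\;\int_0^rV(e^{sL_n}F)(t-s)\,ds\;.
\end{equation}
We always move annihilation letters to the right by this formula, and
creation letters to the left by its adjoint. The two cases are
symmetric, and we write only the first.

A \emph{polynomial} $X$ is a finite signed measure on words of bounded
degree. Its norm is the weighted total variation
$\|X\|=\int\delta^{\deg W}\,|X|(dW)$. A local operator is regarded as
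a polynomial by expanding it in normal monomials and averaging over
the order of the factors $a^*$ and of the factors $a$. A word is
\emph{smooth} if it has no rough letter. It is \emph{ordered} if,
reading to the right from some place of the cyclic list, one meets
first all its letters $a^*$ and then all its letters $a$, within a
time $C\tau$. The smooth letters of an ordered word are unrestricted.

\begin{lemma}
\label{s2}
Let $W$ be a word of degree $2n$, and let $W_{ij}$ be the word formed
by its $i$-th and $j$-th letters. Then
$$
0\;\le\;\av W\;\le\;\frac1{n!}\Big(\sum_{i<j}\av{W_{ij}}\Big)^n\;.
$$
\end{lemma}

The proof combines Asano's contraction \cite{as} with Newman's
derivation of Gaussian inequalities from the Lee-Yang property
\cite{ne}. The same mechanism underlies the negative dependence of the
exclusion process \cite{bbl}.

\begin{proof}
We work on the torus. Call a polynomial in complex variables
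\emph{stable} if it either vanishes identically or has no zero when
all variables have positive real part. By Hurwitz's theorem, limits of
stable polynomials of bounded degree are stable.

Suppose that $f_0+f_1u+f_2v+f_3uv$ is stable and not identically zero,
the $f_i$ depending on other variables. Then $f_0+f_3$ is stable.
Indeed, put $u=v=(1-\zeta)/(1+\zeta)$ and multiply by $(1+\zeta)^2$.
The result has no root in $|\zeta|<1$, constant term
$f_+=f_0+f_1+f_2+f_3$, and coefficient $f_-=f_0-f_1-f_2+f_3$ in front
of $\zeta^2$. Hence $f_+\ne0$ and $|f_-|\le|f_+|$. Thus $f_++rf_-$ is
stable for $0<r<1$, and we let $r\uparrow1$.

Associate to an operator $X$ on the slots the polynomial
$\sum_{A,A'}X(A,A')u^Av^{A'}$, where $A$, $A'$ are sets of occupied
slots. Products and traces of operators are computed by the previous
contraction, so they preserve stability. The operators $z^{s^*s}$,
$1+\lambda s$ and $1+\lambda s^*$ have the polynomials $1+zuv$,
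$1+uv+\lambda v$ and $1+uv+\lambda u$, which are stable in
$(u,v,\lambda)$. For $0\le r\le 1$, the polynomial of $1-r+rT_{12}$ is
$$
(1+u_1v_2)(1+u_2v_2)\big[(1-r)f(u_1)+rf(u_2)\big]\;,\qquad
f(u)=\frac{1+uv_1}{1+uv_2}\;\cdot
$$
It is stable because $f$ maps the right half-plane onto a disc, or a
point, which avoids $0$. Finally, $e^{-tH}$ and the projection on the
symmetric subspace are limits of products of such operators.

Replace each letter $X_i$ of $W$ by $e^{\lambda X_i}$. This is a
product of factors $1+c\lambda s_\xi$ or $1+c\lambda s^*_\xi$ with
$c\ge0$. The correlation becomes a stable polynomial in $\lambda$,
equal to $1$ at the origin. It is even because $\mc N$ is conserved.
Its zeros are therefore imaginary, and it has the form
$\prod_l(1+\alpha_l\lambda^2)$ with $\alpha_l>0$. The coefficient of
$\lambda^{2n}$ is at most $(\sum_l\alpha_l)^n/n!$, and
$\sum_l\alpha_l=\sum_{i<j}\av{W_{ij}}$. Since all matrices involved
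have nonnegative entries, that coefficient is at least $\av W\ge0$.
\end{proof}

\begin{lemma}
\label{s3}
Under \eqref{hyp}, $|\av X|\le C\|X\|$ for every polynomial $X$ made
of ordered words.
\end{lemma}

\begin{proof}
Words of odd degree have zero correlation. By Lemma \ref{s2}, it is
enough to show that the correlation of two letters of an ordered word
is at most $C\delta^2$. On the torus, let
$G(x,u)=\av{a_x(u)\,a^*_0(0)}$. The correlation of $a_x$ and $a^*_y$
is $G(x-y,u)$ or $zG(x-y,u)$, where $u$ is the time needed to go from
the first to the second by moving to the right.

The Fourier transform $\hat G(k,u)$ is a positive combination of
exponentials in $u$, hence log-convex. Moreover
$G(0,\beta)=\av{a^*_0a_0}/z\le\av{n_0}/z$, $G(0,0)\le C$ and, by the
commutation relation, $\hat G(k,0)\le\hat G(k,\beta)+1$. For two rough
letters $u\ge\beta-C\tau$, and
$$
G(x,u)\;\le\;G(0,u)\;\le\;G(0,\beta)^{u/\beta}\,G(0,0)^{1-u/\beta}\;.
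$$
As $N\to\infty$ this is at most $C\delta^2$, because $\av{n_0}\to\rho$
and $(\tau/B)\log B$ is bounded. If one of the letters is smooth, the
correlation is at most
$$
N^{-d}\sum_ke^{-\tau\varepsilon(k)}\big[\hat G(k,\beta)+1\big]\;.
$$
In the limit this is bounded by $\rho/z+P_\tau(0)\le C\delta^2$.
\end{proof}

\subsection*{Smoothing}
We define a \emph{sweep} of an ordered word which contains a letter
$a$. Take the first such letter and move it to the right by
\eqref{duh}. When it reaches the next letter $a$, join the two in a
block and move the block, again by \eqref{duh}. Continue until all the
letters $a$ have been collected, and then move the block for a further
time $\tau$. It stops as soon as this time has elapsed, to the left of
any letter which has the same time. In this last stage, replace
$a(e^{\tau L_n}\mb 1_{\{\mb x\}})$ by
$\pi(\mb x)\psi_{x_1}\cdots\psi_{x_n}$. The result is the \emph{main
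term}. The identity is exact if we add three kinds of \emph{secondary
terms}, in which the motion is interrupted:
\begin{enumerate}
\item the integrals of $V$ in \eqref{duh};
\item the commutator $\sum_yP_\tau(y-x')[a(F),a^*_y]$, each time the
block passes a letter $\psi^*_{x'}$, which is then deleted;
\item the error made in the last replacement, written in rough
letters.
\end{enumerate}
If the word contains letters $a^*$ and no letter $a$, the sweep is
defined symmetrically. A smooth word is left unchanged.

Fix an integer $D$. Let $\mc SW$ be the smooth part of the polynomial
obtained from $W$ after $D/\eta$ successive sweeps of all terms.

\begin{lemma}
\label{s4}
Let $W$ be an ordered word of degree $n$. Then
$\|\mc SW\|\lesssim\delta^n$, and the part of $\mc SW$ of degree
different from $n$ has norm $\lesssim\theta\delta^n$. Up to a
polynomial of negligible norm, the letters created or deleted lie
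within distance $\sqrt\tau\log^3B$ of the rough letters of $W$. Under
\eqref{hyp},
$$
\av W-\av{\mc SW}\;\lesssim\;\delta^nB^{-D}\;.
$$
\end{lemma}

\begin{proof}
All terms of a sweep are ordered. Indeed, the moving block stays to
the right of the letters $a^*$ and to the left of the letters $a$ not
yet collected, it is replaced by normal monomials, and the time
interval occupied by rough letters grows by at most $\tau$.

By Lemma \ref{s1}, the main term has norm at most $C\delta^n$. A term
of the first kind raises the degree by at least $2$, and by \eqref{e2}
its coefficients have total mass at most $C\sqrt\tau$. A term of the
second kind lowers the degree by at most $2$, and its coefficients
have mass at most $C\tau^{-d/2}$. A term of the third kind keeps the
degree and has mass $\lesssim\tau^{-1}$ by \eqref{e1}. By \eqref{par},
the secondary terms have norm $\lesssim\theta\delta^n$.

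Two consecutive main terms give a smooth word. After $D/\eta$ sweeps,
the part which is not smooth has therefore norm
$\lesssim\theta^{D/2\eta}\delta^n=B^{-D}\delta^n$, and Lemma \ref{s3}
bounds its correlation. The assertion on the positions follows from
\eqref{hk} and from $F_t\le Cp_t(\mb x,\cdot)$, since each particle is
a random walk.
\end{proof}

\section{Boltzmann-Gibbs principle}
\label{sec4}

The goal of this section is to prove that the current, seen from a
distance $L$, may be replaced by a polynomial whose norm is of order
$1/L$. The reason is that $J_b$ is odd under reflection, so that its
averages over a scale $L$ nearly cancel. We proceed one scale at a
time, in the spirit of the flow equations of \cite{po}, \cite{du}. Let
$L_0=\sqrt\tau$ and
$$
L_j=\sqrt B\,R^{j-1}\;,\quad T_j=\beta R^{2(j-1)}\quad(j\ge1)\;,\qquad
r_j=L_j\log^3B\quad(j\ge0)\;.
$$
From now on $L_j$ denotes these lengths. Each $T_j$ is a multiple of
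$\beta$ of order $L_j^2$, and $B^{\eta/2d}\le L_{j+1}/L_j\le R$.

Let $W$ be a smooth word, and denote by $J_b(t)W$ the polynomial
obtained by inserting $J_b$ at time $t$, at a specified place of the
list. We define by induction smooth polynomials $\mc J_j(b,t;W)$
which replace $J_b(t)W$, and operations $\mc M_j$ which move one
letter. The definitions for $J^*_b$ and $\psi^*$ are symmetric. Set
$$
\mc J_0(b,t;W)\;=\;\mc S(J_b(t)W)\;.
$$

Suppose that $\mc J_j$ has been defined. Let $W$ be a smooth word with
a distinguished letter $\psi_x(t)$, and let $W'$ be $W$ without this
letter. Move the letter to the right for a time $T=T_{j+1}$. It makes
$T/\beta$ complete turns and comes back to its place. With
$g_s=P_{\tau+s}(\cdot-x)$, formulas \eqref{cur} and \eqref{duh} give
\begin{equation}
\label{one}
\begin{aligned}
\av W\;=\;\av{W^T}\;&+\;\sum_{(x',s)}z^{\nu}\sum_yg_s(y)P_\tau(y-x')
\,\av{(1-2n_y/q)\,W''}\\
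&-\;\frac2q\int_0^Tds\;z^{\nu}\sum_bw_b\,(\nabla_bg_s)\,\av{J_b(t-s)W'}\;.
\end{aligned}
\end{equation}
In $W^T$ the letter $\psi_x$ is replaced by
$z^{T/\beta}\sum_yP_T(y-x)\psi_y$. The first sum runs over the
passages through a letter $\psi^*_{x'}$ of $W'$, and $s$ is the
elapsed time. The word $W''$ is $W'$ without $\psi^*_{x'}$, whose
place is taken by $1-2n_y/q$. Times are read modulo $\beta$, and $\nu$
is the number of passages through time $0$ made so far. Let
$\mc M_jW$ be the polynomial on the right hand side of \eqref{one},
with $n_yW''$ replaced by $\mc S(n_yW'')$ and $J_b(t-s)W'$ replaced by
$\mc J_j(b,t-s;W')$.

A word of $\mc J_j(b,t;W)$ consists of some letters of $W$, which are
untouched, and of \emph{new} letters. We keep this labeling when we
compute the norm. To define $\mc J_{j+1}(b,t;W)$, apply $\mc M_j$
successively to the new letters of each word of $\mc J_j(b,t;W)$,
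skipping those which have been deleted in the meantime, and average
over the order in which they are taken. Letters created during this
step are declared new, but they are not moved.

\begin{proposition}
\label{s5}
Fix $j\ge0$ and a smooth word $W$ of degree $n$.
\begin{enumerate}
\item[(a)] Up to a polynomial of negligible norm, the letters created
or deleted in $\mc J_j(b,t;W)$ lie within distance $r_j$ of $b$.
\item[(b)] Let $i\le j$ be the largest index such that no letter of
$W$ lies within distance $r_i$ of $b$, and $i=0$ if there is none.
Then
$$
\|\mc J_j(b,t;W)\|\;\lesssim\;\delta^{n+3}\,L_0/L_i\;.
$$
\item[(c)] Under \eqref{hyp},
$\av{J_b(t)W}-\av{\mc J_j(b,t;W)}\lesssim\delta^{n+3}B^{-D}L_1\cdots L_j$.
\end{enumerate}
\end{proposition}

The proof is an induction, based on the following estimate.

\begin{lemma}
\label{s6}
Assume that Proposition \ref{s5} holds for $j$. Let $W$ be a smooth
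word of degree $n$ with a distinguished letter at $x$, and let
$T=T_{j+1}$. Then
$$
\|W^T\|\le\delta^n\;,\qquad \|\mc M_jW-W^T\|\;\lesssim\;\theta\,\delta^n\;.
$$
Up to a polynomial of negligible norm, the letters moved, created or
deleted lie within distance $L_{j+1}\log^2B+r_j$ of $x$. Under
\eqref{hyp},
$\av W-\av{\mc M_jW}\lesssim\delta^nB^{-D}L_1\cdots L_{j+1}$.
\end{lemma}

\begin{proof}
Each letter $\psi^*$ is passed once per turn. The coefficients of the
first sum in \eqref{one} have therefore total mass at most
$$
C\sum_{0\le m\le T/\beta}(\tau+m\beta)^{-d/2}\;\lesssim\;\tau^{-d/2}
\;\le\;\theta\,\delta^2\;,
$$
because $d\ge2$. By Lemma \ref{s4}, this sum contributes
$\lesssim\theta\delta^n$ to the norm.

Let $\omega(b)=w_b\int_0^T|\nabla_bg_s|\,ds$. By \eqref{hk},
$\omega(b)\le C(1+|b-x|)^{1-d}$ and $\sum_b\omega(b)\le CL_{j+1}$. In
particular, the sum of $\omega$ over any ball of radius $r\ge1$ is at
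most $Cr$. Classify the bonds according to the index $i$ of
Proposition \ref{s5}(b), relative to $W'$. The bonds of index $i<j$
lie in at most $n$ balls of radius $r_{i+1}$. The currents thus
contribute
$$
\lesssim\;\delta^{n+2}L_0\Big(\sum_{i<j}\frac{r_{i+1}}{L_i}
+\frac{L_{j+1}}{L_j}\Big)\;\lesssim\;\delta^{n+2}L_0R\;\le\;\theta\,\delta^n\;.
$$
The assertion on the positions follows from \eqref{hk}, Lemma \ref{s4}
and Proposition \ref{s5}(a). The last one follows from Lemma \ref{s4},
Proposition \ref{s5}(c) and the bound on $\sum_b\omega(b)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{s5}]
For $j=0$ this is Lemma \ref{s4}, since the monomials of $J_b$ have
degree at least $3$. Assume the proposition for $j$. The passage to
$\mc J_{j+1}$ consists of a bounded number of operations $\mc M_j$.
Lemma \ref{s6} therefore gives (a) and (c) for $j+1$, as well as
$$
\|\mc J_{j+1}(b,t;W)\|\;\lesssim\;\|\mc J_j(b,t;W)\|\;.
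$$
This proves (b) when $i\le j$. It remains to treat $i=j+1$.

Let $Y_j=\mc J_j(b,t;\emptyset)$. A letter of $W$ affects the
construction only through the commutators which delete it. Hence the
terms of $\mc J_{j+1}(b,t;W)$ in which no letter of $W$ is deleted add
up to $Y_{j+1}$, with the letters of $W$ inserted. The insertion is
unambiguous: at equal times, new letters $\psi$ lie to the left of the
letters of $W$ and new letters $\psi^*$ to the right. By (a), the
other terms are negligible. We must thus show that
$\|Y_{j+1}\|\lesssim\delta^3L_0/L_{j+1}$, knowing that
$\|Y_j\|\lesssim\delta^3L_0/L_j$.

Let $Q$ be the linear map which performs the substitution
$W\mapsto W^T$, $T=T_{j+1}$, on every letter of a word. By Lemma
\ref{s6},
\begin{equation}
\label{e3}
\|Y_{j+1}-QY_j\|\;\lesssim\;\theta\,\|Y_j\|\;.
\end{equation}
For $b=(x,y)$, let $\vartheta$ be the reflection $v\mapsto x+y-v$,
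acting on the positions of the letters. Since $w$ is symmetric, all
our operations commute with $\vartheta$. Since $\vartheta J_b=-J_b$,
we get $Y_j=(Y_j-\vartheta Y_j)/2$. If $v$ is within distance $r_j$ of
$b$, then by \eqref{hk}
$$
\sum_u\big|P_T(u-v)-P_T(u-\vartheta v)\big|\;\le\;C\,r_j/L_{j+1}\;.
$$
Changing one letter at a time, we obtain
$\|QU-Q\vartheta U\|\le C(r_j/L_{j+1})\|U\|$ for every word $U$ whose
letters are within distance $r_j$ of $b$. By (a), \eqref{e3} and
$\theta\le R^{-1}\le L_j/L_{j+1}$, we conclude that
$\|Y_{j+1}\|\lesssim\delta^3L_0/L_{j+1}$.
\end{proof}

We can now solve the equations. Place $n_0$ at time $\beta$ and carry
the first letter of each of its monomials to the right end. This gives
$\rho/z=\av\Omega$, where $\Omega$ is made of ordered words of degree
at least $2$ and $\|\Omega\|\le C\delta^2$.

Fix $M\ge1$ and let $j_*=\lceil(M+1)/2\eta\rceil$. For a nonempty
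smooth word, let $\mc M_*W$ be $\mc M_{j_*}W-W^T$, $T=T_{j_*+1}$,
averaged over the choice of the distinguished letter. Let $\mc M_*$
fix the empty word. For $k\ge1$, denote by $\Phi(\beta)$ the
coefficient of the empty word in $\mc M_*^k\mc S\Omega$.

\begin{corollary}
\label{s7}
For all $M$, $A\ge1$ there exist $D$, $k$, $B_0$ such that
\eqref{hyp} holds and
$$
|\rho(\beta,z)/z-\Phi(\beta)|\;\le\;B^{-A}
$$
whenever $B\ge B_0$, $B\le\beta\le e^2B$ and $0<z\le1-B^{-M}$.
\end{corollary}

\begin{proof}
Since $T/\beta\ge B^{M+1}$, we have $z^{T/\beta}\le e^{-B}$, and $W^T$
is negligible. The product $L_1\cdots L_{j_*+1}$ is at most $B^{C(M)}$,
with an exponent which does not depend on $D$. Take $D>C(M)+A+d$.

Assume \eqref{hyp}. By Lemmas \ref{s3}, \ref{s4} and \ref{s6},
$\av\Omega-\av{\mc M_*^k\mc S\Omega}\lesssim B^{-A-d}$. By the same
lemmas, $\|\mc M_*^k\mc S\Omega\|\lesssim\theta\delta^2$ and the part
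of positive degree has norm $\lesssim\theta^k$. For $k>A/2\eta$ and
$B$ large, we get the stated estimate and also $\rho/z\le\delta^2/2$.

For fixed $\beta$, the function $\rho/z$ is continuous and tends to
$b_1=P_\beta(0)<\delta^2/2$ as $z\downarrow0$. We have just seen that
it takes no value in $(\delta^2/2,\delta^2]$ on $(0,1-B^{-M}]$. Hence
\eqref{hyp} holds on this whole interval.
\end{proof}

\section{Expansion in powers of the temperature}
\label{sec5}

It remains to find how $\Phi$ depends on $\beta$. Let $\mc V_K$ be the
linear span of the functions $\beta^{-j/2}(\log\beta)^m$, where
$|j|\le K$, $0\le m\le K$, and $j$ is even if $d$ is even. Denote by
$\mathrm{dist}_B(f,\mc V_K)$ the distance from $f$ to $\mc V_K$ in the
supremum norm of $[B,e^2B]$. The main result of the section is the
following.

\begin{proposition}
\label{s8}
For all $M$, $A\ge1$ there exist $K$, $B_0$ such that
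$$
\mathrm{dist}_B\big(\rho(\cdot,z)/z,\mc V_K\big)\;\le\;2B^{-A}
$$
for all $B\ge B_0$ and $0<z\le1-B^{-M}$.
\end{proposition}

We first examine a single graph. Fix $n\ge1$, $C_0\ge1$ and a finite
connected oriented graph with a root. Loops and multiple lines are
allowed. Let $\tau\le\sigma\le C_0\tau$ and $0\le u\le C_0\tau$.
Attach to each line $e=(e_-,e_+)$ an integer $m_e\ge0$, a set
$A_e\subset\{1,\dots,n\}$, a site $x_e$ with
$|x_e|\le C_0\sqrt\tau\log^3B$, and a number $u_e\le C_0\tau$. Assume
that $u_e\ge\tau$ if $A_e$ is empty and $u_e\ge\tau-2\sigma/3$
otherwise. For $s_1,\dots,s_n\ge\sigma$ with $\sum_is_i=\beta-u$, set
\begin{equation}
\label{gr}
\ell_e=m_e\beta+\sum_{i\in A_e}s_i+u_e\;,\qquad
F(s)=\sum_{(y_v)}\prod_eP_{\ell_e}(y_{e_+}-y_{e_-}+x_e)\;.
\end{equation}
The sum is over the positions of the vertices, the root being at the
origin. Note that $\ell_e\ge\tau$ and $0\le F\le1$. Let $I(\beta)$ be
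the integral of $F$ over this simplex with respect to
$ds_1\cdots ds_{n-1}$.

\begin{lemma}
\label{s9}
For every $A$ there exist $K$ and $C$ such that
$\mathrm{dist}_B(I,\mc V_K)\le CB^{-A}$. They depend only on $A$, $n$,
$C_0$, $d$, $w$ and the graph.
\end{lemma}

\begin{proof}
We use Hepp's sectors \cite{he}. After a permutation, we may restrict
the integral to $s_1\le\dots\le s_n$. Let $v_0=n\sigma$ and
$v_i=\sum_l\min(s_l,s_i)$. The sector becomes
$v_0\le v_1\le\dots\le v_n=\beta-u$. Each $s_i$ is a fixed linear
combination of $v_1,\dots,v_i$, and $s_i\ge v_i/n$. Put
$y_i=(v_{i-1}/v_i)^{1/2}$. Substituting $\beta=v_n+u$, we regard $F$
as a function of $y\in(0,1]^n$. We claim that, up to a negligible
error, it extends smoothly to $[0,1]^n$, with each derivative
$\lesssim1$.

Give to the line $e$ the scale $\lambda_e=m_ev_n$ if $m_e\ge1$, and
$\lambda_e=v_i$ with $i=\max(A_e\cup\{0\})$ otherwise. These scales
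are ordered in the same way throughout the sector. The ratio
$\ell_e/\lambda_e$ is a polynomial in $y_1^2,\dots,y_n^2$ with bounded
coefficients, and it is bounded below by a positive constant. The
quantities $\lambda_e^{-1/2}\sqrt\tau$, and
$(\lambda_e/\lambda_f)^{1/2}$ for $\lambda_e\le\lambda_f$, are
monomials in $y$ with coefficient at most $1$.

By Fourier inversion, $F$ is the average of
$\prod_e\exp\{ik_e\cdot x_e-\ell_e\varepsilon(k_e)\}$ over the momenta
$k_e\in(\bb R/2\pi\bb Z)^d$ which are conserved at each vertex. Choose
a spanning tree which is minimal for the order of the scales. The
momenta $k_f$ of the lines outside the tree are independent and
uniform, and every $k_e$ is a signed sum of such $k_f$ with
$\lambda_f\ge\lambda_e$. Insert factors $\chi(k_f)$, where $\chi$ is
smooth, supported in the unit ball and equal to $1$ near the origin.
The error is $O(e^{-c\tau})$. After the substitution
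$k_e=\lambda_e^{-1/2}\kappa_e$, we are left with
$$
\int\prod_e\exp\Big\{i\lambda_e^{-1/2}\kappa_e\cdot x_e
-\frac{\ell_e}{\lambda_e}\,\tilde\varepsilon(\lambda_e^{-1/2},\kappa_e)\Big\}
\prod_f\frac{\chi(\lambda_f^{-1/2}\kappa_f)\,d\kappa_f}{(2\pi)^d\lambda_f^{d/2}}\;,
$$
where $\kappa_e=\sum_f\pm(\lambda_e/\lambda_f)^{1/2}\kappa_f$ and
$\tilde\varepsilon(a,\kappa)=a^{-2}\varepsilon(a\kappa)$. The function
$\tilde\varepsilon$ is smooth and nonnegative, its derivatives grow
polynomially in $\kappa$, and $\tilde\varepsilon\ge c|\kappa|^2$ when
$|a\kappa|\le1$. Differentiation under the integral proves the claim,
uniformly in the $m_e$. A change of sign of $y_i$ in the integrand is
compensated by changing the sign of some $\kappa_f$, except in the
factors $\lambda_f^{-d/2}$. For even $d$, the extension is thus even
in each $y_i$.

Let $\xi=(v_0/v_n)^{1/2}\le CB^{-\eta/2d}$. Since
$v_i=v_n\prod_{l>i}y_l^2$, the contribution of the sector is, up to a
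negligible error,
\begin{equation}
\label{e4}
v_n^{n-1}\int_{y_1\cdots y_n=\xi}f(y)\prod_{i<n}\frac{dy_i}{y_i}\;,
\end{equation}
where $f$ does not depend on $\beta$ and has the same smoothness and
parity. Fix an integer $K'$. By Taylor's formula in each variable, $f$
is a finite sum of terms
$$
\prod_{i\in E}y_i^{\alpha_i}\;g\big((y_i)_{i\notin E}\big)\;,\qquad
0\le\alpha_i<K'\;,\qquad g\lesssim Y^{K'}\;,\quad Y=\prod_{i\notin E}y_i\;,
$$
with $E\subset\{1,\dots,n\}$. The term $E=\emptyset$ contributes
$\lesssim\xi^{K'}$ to the integral. If $E\ne\emptyset$, the
multiplicative convolution of the functions
$y^{\alpha_i}\mb 1\{y\le1\}$, $i\in E$, coincides on $(0,1]$ with a
linear combination $\Psi$ of functions $y^{\alpha_i}(\log y)^m$,
$m<n$. The term then contributes
$$
\int\Psi(\xi/Y)\,\mb 1\{Y\ge\xi\}\,g\prod_{i\notin E}\frac{dy_i}{y_i}\;\cdot$$
Removing the indicator causes an error $\lesssim\xi^{K'}$ and leaves a
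combination of the functions $\xi^{\alpha_i}(\log\xi)^m$ with
coefficients $\lesssim1$. For even $d$ only even $\alpha_i$ occur.
Finally, write $v_n=\beta-u$ and expand in $u/\beta=O(B^{-\eta/d})$ to
order $K'$. We find that \eqref{e4} is at distance
$\lesssim B^{n-K'\eta/2d}$ from $\mc V_{3K'+2n}$. It suffices to take
$K'$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{s8}]
By Corollary \ref{s7}, it is enough to approximate $\Phi$. We show
that $\Phi$ is a superposition of integrals $I$ with weights
independent of $\beta$. Expand all the operations which define $\Phi$,
without using any cancellation. Each term results from a bounded
number of sweeps and moves.

We associate a graph to each term. Its root corresponds to
$\mc S\Omega$. There is one more vertex for each factor $1-2n_y/q$ and
for each current produced in \eqref{one}, together with the operation
$\mc S$ applied to it. The position $y_v$ of such a vertex is the site
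$y$ or the first endpoint of the bond. The lines are the smooth
letters, followed through their complete turns. Each is created at a
vertex, and it disappears at a vertex, either by producing a current
or in a commutator. The graph is connected, because every vertex other
than the root is produced by an earlier letter.

Sum over the intermediate positions of a letter. By the semigroup
property, it contributes a factor $P_{\ell_e}(y_{e_+}-y_{e_-}+x_e)$,
where $\ell_e-\tau$ is the total time for which it was moved. A
gradient $\nabla_b$ is split into two such terms. The vector $x_e$
records the sites of creation and disappearance relative to the two
vertices. The remaining factors, which come from the sweeps, are
invariant under translations of each vertex.

Consider now the times. Call \emph{marked} the time $0$ and the times
of the currents. In each integral in \eqref{one}, replace $s$ by the
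number of complete turns and by the time $t-s$ modulo $\beta$. The
former ranges over a set independent of $\beta$, because $T_j/\beta$
depends only on $B$. The latter is integrated with respect to the
Lebesgue measure on the circle. A sweep displaces times by $O(\tau)$,
a complete turn does not displace them, and a commutator occurs at the
time of an existing letter. Hence there is $\sigma=C\tau$ such that
all sweeps and all resting letters lie within $\sigma/3$ of a marked
time.

The marked times cut the circle into arcs. Call an arc long if its
length exceeds $\sigma$. For $B$ large there is at least one. Fix the
following data: the cyclic order of the marked times, the set of long
arcs, the lengths of the other arcs, the times and sites internal to
the sweeps relative to their vertices, the numbers of turns, and all
other discrete choices. The variables left are the positions $y_v$ and
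the lengths $s_1,\dots,s_n$ of the long arcs. These range over
$s_i>\sigma$, $\sum_is_i=\beta-u$, where $u$ is the total length of
the other arcs.

No sweep reaches the midpoint of a long arc. The order of the letters,
the coefficients of the sweeps and the powers of $z$ are therefore
determined by the fixed data. They do not depend on $\beta$ or on the
$s_i$. The time $\ell_e$ has the form \eqref{gr}, where $m_e$ is the
number of complete turns of the letter and $A_e$ is the set of long
arcs whose midpoint it crosses in its last, incomplete turn. The lower
bounds on $u_e$ hold because each end of this last trip lies within
$\sigma/3$ of a marked time.

We conclude that $\Phi(\beta)=\int I(\beta)\,d\mu$ on $[B,e^2B]$,
where $\mu$ is a signed measure on the fixed data which depends on $B$
and $z$ but not on $\beta$. Finitely many graphs occur. The total
variation of $\mu$ is at most $CB^{C}$, since the number of operations
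is bounded and each has polynomially many turns and polynomial mass.
By the tail bound used in Lemma \ref{s4}, the data for which some
$|x_e|$ exceeds $C_0\sqrt\tau\log^3B$ have negligible mass. They may
be discarded because $I\le\beta^{n-1}$. The distance to $\mc V_K$ is a
seminorm, so Lemma \ref{s9}, with the exponent $A+C+1$, completes the
proof.
\end{proof}

The approximation given by Proposition \ref{s8} depends on $B$. The
last lemma patches these approximations together.

\begin{lemma}
\label{s10}
Fix $K$, $C_0$ and $A>0$ with $2A\notin\bb Z$. Let $n_0\ge0$ be an
integer and let $f$ be a function on $[e^{n_0},\infty)$ such that
$|f|\le C_0$ and $\mathrm{dist}_{e^n}(f,\mc V_K)\le C_0e^{-An}$ for
all integers $n\ge n_0$. There exists $g$ in $\mc V_K$, containing
only terms with $j<2A$ and with coefficients at most $Ce^{An_0}$, such
that
$$
|f(\beta)-g(\beta)|\;\le\;C\,e^{An_0}\beta^{-A}\;,\qquad\beta\ge e^{n_0}\;.
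$$
Here $C=C(K,C_0,A)$. Each coefficient of $g$ is a limit of finite
linear combinations of values of $f$. The combinations do not depend
on $f$, and the rate of convergence depends only on $K$, $C_0$, $A$.
\end{lemma}

\begin{proof}
In the variable $t=\log\beta$, the space $\mc V_K$ is finite
dimensional and translation invariant. Choose a projection onto
$\mc V_K$ by interpolation at finitely many points of $[0,2]$, let
$\Pi_n$ be its translate to $[n,n+2]$, and set $g_n=\Pi_nf$. Then
$|f-g_n|\le Ce^{-An}$ on $[n,n+2]$, so that $|g_{n+1}-g_n|\le Ce^{-An}$
on $[n+1,n+2]$. Let $g^j_n$ be the part of $g_n$ which is a polynomial
multiple of $e^{-jt/2}$. By the equivalence of norms, for all real
$t$,
$$
|g^j_{n+1}(t)-g^j_n(t)|\;\le\;C\,e^{-An}\,(1+|t-n|)^K\,e^{-j(t-n)/2}\;,
$$
and similarly
$|g^j_{n_0}(t)|\le C(1+|t-n_0|)^Ke^{-j(t-n_0)/2}$.

If $j<2A$, summation from $n$ to infinity shows that $g^j_n$ converges
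to a limit $g^j$, with coefficients at most $Ce^{An_0}$, and that
$|g^j-g^j_n|\le Ce^{-An}$ on $[n,n+2]$. If $j>2A$, summation from
$n_0$ to $n$ gives $|g^j_n|\le Ce^{-A(n-n_0)}$ on $[n,n+2]$. The
function $g=\sum_{j<2A}g^j$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $A=J/2+1/4$ and $M=A$. We have
$$
p(\beta,z)\;=\;\int_0^z\frac{\rho(\beta,z')}{z'}\,dz'\;,\qquad 0\le z\le1\;.
$$
Since $0\le\rho\le q$, the part $z'>1-B^{-M}$ contributes at most
$CB^{-A}$. Proposition \ref{s8} therefore gives
$\mathrm{dist}_B(p(\cdot,z),\mc V_K)\le CB^{-A}$, uniformly in
$z\in[0,1]$. Lemma \ref{s10} yields the expansion, with coefficients
which are uniform limits of continuous functions of $z$. By uniqueness
of asymptotic expansions, they do not depend on $J$. In particular,
for each $j$ finitely many powers of the logarithm occur. By
\eqref{hyp}, $p=O(\beta^{-d/2+3\eta})$, so that the terms with $j<d$
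vanish.

Fix now $r<r'<1$. For $\beta$ in $[e^n,e^{n+2}]$, the function
$z\mapsto(p-\Pi_np)(\beta,z)$ is analytic and bounded by $C$ in
$|z|<r'$, and it is at most $Ce^{-An}$ on $[0,r')$. By the two
constants theorem, it is at most $Ce^{-\kappa An}$ in $|z|\le r$,
where $\kappa>0$ depends only on $r$, $r'$. Since $A$ is arbitrarily
large, Lemma \ref{s10} shows that the expansion holds to all orders
uniformly in $|z|\le r$, with coefficients analytic in $|z|<r$.
Cauchy's formula gives the expansion of $b_n$ and identifies
$b_{n,j,m}$ as the Taylor coefficients of $c_{j,m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $A=J/2+1/4$ and $M\ge\max\{1,2A/\gamma\}$. By Proposition \ref{s8}
and \eqref{hyp}, Lemma \ref{s10} applies to $\rho(\cdot,z)/z$ with an
integer $n_0$ such that $e^{n_0}\le C(1-z)^{-1/M}$. By Cauchy's
formula and the previous proof, the coefficients it provides are the
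$c'_{j,m}(z)$. This gives the bound on $c'_{j,m}$, and the estimate
for $\beta\ge e^{n_0}$. For $2\le\beta\le e^{n_0}$, the left hand side
is at most $Ce^{An_0}\le Ce^{2An_0}\beta^{-A}$, which is enough by the
choice of $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{t3}]
The function $p(\cdot,1)$ is convex, so its one-sided derivatives lie
between the backward and forward difference quotients of step
$\beta^{-A}$. Replace $p$ in these quotients by a truncation $g$ of
its expansion with error $O(\beta^{-2A})$. Since $g''$ is bounded,
both quotients are $g'(\beta)+O(\beta^{-A})$, and $A$ is arbitrary.
\end{proof}

\end{document}
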